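\documentclass[oneside,english]{amsart}
\usepackage{geometry,amsthm,amssymb,hyperref}
\usepackage[all,cmtip]{xy}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title{Smoothing bundles and the Hodge filtration}
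\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce smoothing bundles on a smooth affine variety: infinite idempotent matrices of regular functions, of bounded degree, which differ from a constant projection by a rapidly decreasing matrix. We show that a class in topological $K$-theory comes from a smoothing bundle if and only if its Chern character lies in $\bigoplus_p F^pH^{2p}$, where $F$ is Deligne's Hodge filtration. This extends the Lefschetz theorem on $(1,1)$ classes to all degrees and all weights, with integer coefficients. We deduce a description of Hodge classes by finite matrices, and an interpretation of the rational classes in every step of the Hodge filtration. The Hodge conjecture becomes the assertion that, on a Jouanolou device, rapid decrease may be replaced rationally by finite support.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

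A topological line bundle on a smooth projective variety $X$ is holomorphic exactly when its first Chern class lies in $F^1H^2$. Gualtieri and Luk~\cite{GL} extended this prequantization theorem to the complement $U=X\setminus D$ of a simple normal crossings divisor, where the integral classes in $F^1\cap W_3H^2(U)$ are those of meromorphic line bundles. They also raised the wider problem of finding the geometric objects behind the integral classes in other parts of the Hodge and weight filtrations. For a topological vector bundle $\xi$ of any rank, the natural condition is
\begin{equation}\label{hodge}
\ch_p(\xi)\in F^pH^{2p}(U,\CC)\quad\text{for all }p.
\end{equation}
Algebraic bundles satisfy it, but they miss all classes of weight above $2p$, as well as some integral classes of weight $2p$. That they account for the rational classes of weight $2p$ is the Hodge conjecture.

We show that for affine $U$, condition~\eqref{hodge} nevertheless has an exact meaning in terms of regular functions. It holds if and only if $\xi$ is the $K$-theory class of an idempotent
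\[
e=e_0+f_1k_1+\dots+f_rk_r,
\]
where the $f_i$ are regular functions on $U$, $e_0$ is a constant projection, and the $k_i$ are rapidly decreasing infinite matrices (Theorem~\ref{main}). The result may also be stated with finite matrices. Every topological bundle is stably represented by bounded $N\times N$ matrices of regular functions which are idempotent up to an error $O(N^{-a})$, for any given $a$. As $a\to\infty$, the degree needed stays bounded if~\eqref{hodge} holds, and grows linearly if it does not (Corollary~\ref{dichotomy}).

The idea of measuring how transcendental a representative of a class on an affine variety must be is due to Griffiths and Cornalba~\cite{G,CG}, who used holomorphic functions of finite order. The $K$-theory of operator ideals was related to cyclic homology by Wodzicki~\cite{Wo} and by Corti\~nas and Thom~\cite{CT}, whose theorem is our starting point. Closest in spirit is the modified Hodge conjecture in Clausen's account~\cite{Cl} of his work with Scholze. It predicts that the $K$-theory of nuclear modules on a complex manifold is its Deligne $K$-theory; see~\cite{Jin} for the link with operator ideals. For classes coming from a projective variety, our existence statement is of the kind that this conjecture predicts. We neither use nor prove the conjecture. It concerns the underlying complex manifold, and imposes no condition on a bundle over a Stein manifold. Our objects are algebraic in the variables of $U$, and this is why they detect its mixed Hodge structure.

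In Section~\ref{sec2} we define smoothing bundles and prove the necessity of~\eqref{hodge} by a curvature estimate. In Section~\ref{sec3} we compute the Hochschild homology of the tower of Schatten ideals, and show that a class satisfying~\eqref{hodge} lifts through this tower in a logarithmic version of $K$-theory. In Section~\ref{sec4} we use the projectivity of the strata of $D$ to bound the degrees of all these lifts at once, and we assemble them into one idempotent. The use of infinite products of categories there is borrowed from Efimov's work on inverse limits~\cite{E}. Section~\ref{sec5} contains applications and examples.

\section{Smoothing bundles}\label{sec2}

Throughout, $U$ is a connected smooth affine variety over $\CC$ of dimension $n\geq1$, with coordinate ring $A$. We fix a smooth projective $X\supset U$ whose boundary $D=\sum D_j$ has simple normal crossings, and put $V_d=H^0(X,\OO(dD))\subset A$. Tensor products are algebraic and over $\CC$ unless marked otherwise. If $V\subset A$ is finite-dimensional and $J$ is a space of operators, we measure an element of $V\otimes J$ by its coefficients in a fixed basis of $V$, using the operator norm unless stated otherwise. We write $s_1(k)\geq s_2(k)\geq\cdots$ for singular values and $\LL^p$ for the Schatten ideals.

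Choose Hermitian metrics on the $\OO(D_j)$, let $\sigma_j$ be the canonical sections, and put
\[
\rho=-\sum_j\log|\sigma_j|,\qquad U_T=\{\rho\leq T\}.
\]
Functions in $V_d$ are $O(e^{d\rho})$. Since $\rho$ has no critical points near $D$, there is a $T_0$ such that $U_T$ is a compact deformation retract of $U$ for all $T\geq T_0$. We call $U_{T_0}$ the \emph{core}, and identify its topological $K$-theory with $K^0(U)$.

Let $e_0$ be the projection of $\ell^2(\ZZ)$ onto the negative indices. Let $\mathcal S$ be the algebra of matrices $(k_{ij})_{i,j\in\ZZ}$ with $k_{ij}=O((1+|i|+|j|)^{-a})$ for every $a$, that is, of smoothing operators on the circle.

\begin{Definition}
A \textbf{\textit{smoothing bundle}} on $U$ is an idempotent $e\in e_0+A\otimes\mathcal S$.
\end{Definition}

The images of the $e(z)$ form an algebraic family of points in the restricted Grassmannian of~\cite{PS}. On the core, $e-e_0$ is a continuous family of compact operators, so $[e]-[e_0]$ defines a \emph{class} $\cl(e)\in K^0(U)$. The same construction gives a homomorphism $\cl:K_0(A\otimes\LL^p)\to K^0(U)$. The classes of those $e$ for which $e-e_0$ has finitely many nonzero entries form the image of the algebraic group $K_0(A)$.

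If $e$ is a matrix with $\|e^2-e\|<1/4$, then
\[
\pi(e)=\tfrac12+(e-\tfrac12)\bigl(1+4(e^2-e)\bigr)^{-1/2}
\]
is an idempotent, depending holomorphically on $e$.

\begin{Definition}
An \textbf{\textit{approximate projector}} of degree $d$ and accuracy $a>0$ is a bounded sequence $e_N\in V_d\otimes M_N(\CC)$ with $e_N^2-e_N=O(N^{-a})$ in $V_{2d}\otimes M_N(\CC)$. It \emph{represents} $\xi\in K^0(U)$ if, for large $N$, the class of the bundle $\mathrm{im}\,\pi(e_N)$ on the core differs from $\xi$ by an integer.
\end{Definition}

Let $\Pi_N$ be the projection onto the first $N$ basis vectors of $\ell^2(\ZZ)$, taken in the order $0,-1,1,-2,\dots$.

\begin{Lemma}\label{truncation}
Let $e\in e_0+V_d\otimes\LL^p$ be idempotent. After a unitary change of basis commuting with $e_0$, the matrices $e_N=\Pi_Ne\Pi_N$ form an approximate projector of degree $d$ and accuracy $1/p$ which represents $\cl(e)$. If the coefficients of $e-e_0$ lie in every $\LL^p$, $p>0$, then one basis works for all $p$, and in this basis $e$ is a smoothing bundle.
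\end{Lemma}

\begin{proof}
Put $k=e-e_0$, and split its coefficients into blocks according to $\mathrm{im}\,e_0\oplus\ker e_0$. In each summand, interleave an orthonormal basis with the finitely many sequences of left and right singular vectors of these blocks, and apply the Gram--Schmidt process. In the resulting basis, $(1-\Pi_N)k$ and $k(1-\Pi_N)$ are $O(N^{-1/p})$. The assertions follow, since
\[
e_N^2-e_N=-\Pi_Nk(1-\Pi_N)k\Pi_N
\]
and $\pi(e_N)+(1-\Pi_N)e_0$ tends to $e$ uniformly on the core.
\end{proof}

\subsection{Mixed Hodge theory}\label{mht}

\begin{Definition}
A class $\xi\in K^0(U)$ is a \textbf{\textit{Hodge class}} if it satisfies~\eqref{hodge}. We impose no condition on weights.
\end{Definition}

We shall use the dual description of the Hodge filtration~\cite{D}. The complex $\Omega_X^\bullet(\log D)(-D)$ resolves the extension by zero of $\CC_U$, and so does its Dolbeault resolution $\mathcal A^\bullet$. The filtration by holomorphic degree induces the Hodge filtration on $H_c^\bullet(U,\CC)$, and its spectral sequence degenerates at $E_1$. Under Poincar\'e duality,
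\begin{equation}\label{duality}
F^pH^{2p}(U,\CC)=\bigl(F^{n-p+1}H_c^{2n-2p}(U,\CC)\bigr)^\perp.
\end{equation}

\begin{Proposition}\label{necessity}
If $\xi$ is represented by an approximate projector of degree $d$ and accuracy $a>2nd$, then $\xi$ is a Hodge class.
\end{Proposition}

\begin{proof}
Fix $1\leq p\leq n$ and a number $\kappa$ with $2d/a<\kappa<1/n$. For large $T$ put $N=\lceil e^{\kappa T}\rceil$. All constants below are independent of $T$. On $U_{T+2}$ we have $e_N=O(e^{dT})$ and $e_N^2-e_N=O(e^{(2d-a\kappa)T})$. Hence $\pi=\pi(e_N)$ is a holomorphic idempotent there, of norm $O(e^{dT})$. Its image $E$ has some rank $r\leq N$ and inherits a metric from $\CC^N$. The corresponding Chern character form $\theta$, of type $(p,p)$, represents $\ch_p(\xi)$.

We first bound the mass of $\theta$. Let $\omega\geq0$ be minus the first Chern form of $E$, and put $\psi=\log\|\Lambda^r\pi\|^2$. Locally $\Lambda^r\pi=v\otimes w$, where $v$ is a holomorphic frame of $\det E$ and $w$ is holomorphic and nowhere zero. Therefore
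\[
\omega=\tfrac{i}{2\pi}\partial\bar\partial\log|v|^2\leq\tfrac{i}{2\pi}\partial\bar\partial\psi,\qquad 0\leq\psi\leq CNT.
\]

Cover $D$ by finitely many charts in which $D=\{z_1\cdots z_m=0\}$, and use the coordinates $(\log z_1,\dots,\log z_m,z_{m+1},\dots,z_n)$ on $U$. Their Euclidean metrics $\omega_0$ are uniformly equivalent to a fixed Hermitian metric on $T_X(-\log D)$, which we use for norms and volumes. The shell $\Sigma_T=\{T-1\leq\rho\leq T\}$ is covered by $O(T^n)$ coordinate balls of a fixed small radius, whose doubles lie in $U_{T+1}$.

At a point, take an $\omega_0$-orthonormal frame diagonalizing $\omega$. Up to a constant, the eigenvalues $\lambda_i$ are the squared Hilbert--Schmidt norms of the components $\beta_i$ of the second fundamental form of $E$. Each coefficient of $\theta$ is a fixed linear combination of terms
\[
\tr(\beta_{j_1}^*\beta_{i_1}\cdots\beta_{j_p}^*\beta_{i_p}),
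\]
with distinct $i$'s and distinct $j$'s. Such a term is at most $C\prod_l(\lambda_{i_l}\lambda_{j_l})^{1/2}$ in absolute value. Thus $|\theta|\,\omega_0^n\leq C\omega^p\wedge\omega_0^{n-p}$, with $C$ independent of $N$. The Chern--Levine--Nirenberg inequality bounds the mass of $(i\partial\bar\partial\psi)^p$ on a ball by a constant times the supremum of $|\psi|^p$ on its double. We obtain
\begin{equation}\label{mass}
\int_{\Sigma_T}|\theta|\leq CT^n(NT)^p.
\end{equation}

Now let $\eta$ be a closed section of $F^{n-p+1}\mathcal A^{2n-2p}$. The complex $\mathcal A^\bullet$ is fine, and exact at all points of $D$. Hence $\eta=d\zeta$ near $D$ for a section $\zeta$ of $\mathcal A^\bullet$, and $|\zeta|=O(e^{-\rho})$. Let $\chi$ be a fixed function of $\rho-T$, equal to $1$ on $U_{T-1}$ and to $0$ outside $U_T$. The compactly supported form $\chi\eta+d\chi\wedge\zeta$ represents $[\eta]$, and $\theta\wedge\eta=0$ for reasons of type. By~\eqref{mass},
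\[
\langle\ch_p(\xi),[\eta]\rangle=\int_{\Sigma_T}\theta\wedge d\chi\wedge\zeta=O\bigl(T^{2n}e^{(n\kappa-1)T}\bigr).
\]
Let $T\to\infty$ and apply~\eqref{duality}.
\end{proof}

\subsection{Trace class coefficients}

If rapid decrease is weakened to the trace class condition, no obstruction remains.

\begin{Proposition}\label{traceclass}
The map $\cl:K_0(A\otimes\LL^1)\to K^0(U)$ is surjective.
\end{Proposition}

\begin{proof}
Let $Y\to X$ be a Jouanolou device, that is, a torsor under a vector bundle whose total space is affine~\cite{Jo}. Let $D_Y$ be the preimage of $D$, and let $Y'$ be the affine scheme obtained by gluing two copies of $Y$ along $D_Y$. The graph $\Gamma\subset U\times X$ of the inclusion does not meet $U\times D$. The pullback of $\OO_\Gamma$ therefore defines a relative class in $K_0(U\times Y,U\times D_Y)$. By excision for $K_0$, it extends by zero over the second copy of $Y$ to a class $\delta\in K_0(A\otimes\OO(Y'))$.

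Topologically, $\OO_\Gamma$ is the Thom class of the graph, and slant product with it is the Poincar\'e--Lefschetz isomorphism from the topological $K$-homology of $(X,D)$ to $K^0(U)$. Since $Y'$ retracts onto the second copy of $Y$, its $K$-homology surjects onto that of $(Y,D_Y)\simeq(X,D)$. Thus any $\xi\in K^0(U)$ equals $\delta/\gamma$ for an even $K$-homology class $\gamma$ of $Y'(\CC)$.

By~\cite{BHS}, $\gamma$ is represented by a closed even-dimensional spin$^c$ manifold $M$, a vector bundle on it, and a map $\varphi:M\to Y'(\CC)$. We may take $\varphi$ to be simplicial for a smooth triangulation of $M$ and a semialgebraic triangulation of a compact part of $Y'(\CC)$. It is then H\"older continuous, with some exponent $\alpha>0$.

Let $\Phi$ be the phase of the twisted Dirac operator of $M$. For $f\in\OO(Y')$, the commutator $[\Phi,f\circ\varphi]$ has an integral kernel of size $O(\mathrm{dist}^{\alpha-\dim M})$. It thus lies in $\LL^p$, for some finite $p\geq1$ independent of $f$. Make $\Phi$ unitary by adding spaces on which functions act by zero, as in~\cite{Co}. We obtain two representations of $\OO(Y')$, namely $f\circ\varphi$ and $\Phi^{-1}(f\circ\varphi)\Phi$, which agree modulo $\LL^p$. Their difference sends $\delta$ to an element of $K_0(A\otimes\LL^p)$, whose class is the family index $\delta/\gamma=\xi$. Finally, $\LL^p/\LL^1$ is a nilpotent algebra, so this element comes from $K_0(A\otimes\LL^1)$.
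\end{proof}

\section{Logarithmic $K$-theory with operator coefficients}\label{sec3}

Let $B$ be the algebra of bounded operators on a separable infinite-dimensional Hilbert space $H$. For integers $a\geq1$ put
\[
J_a=\LL^{1/a},\qquad Q_a=B/J_a,
\]
so that $J_a^2=J_{2a}$. For a localizing invariant $E$ and a $\CC$-linear dg category $\TT$, let $E(\TT;J_a)$ be the fibre of $E(\TT\otimes B)\to E(\TT\otimes Q_a)$. We write $Y$ in place of $\Perf(Y)$. We use nonconnective $K$-theory $K$, homotopy $K$-theory $KH$, and the Hochschild and cyclic theories $HH$, $HC$, $HN$, $HP$ of~\cite{L}. The latter are taken \emph{over $\QQ$}, unless they carry a superscript $\CC$.

\begin{Theorem}[Corti\~nas--Thom {\cite[\S6 and Theorem 7.1.1]{CT}}]\label{ct}
For every quasi-projective variety $Y$, the Chern characters give a homotopy cartesian square
\[
\xymatrix{K(Y;J_a)\ar[r]\ar[d]&HN(Y;J_a)\ar[d]\\ KH(Y;J_a)\ar[r]&HP(Y;J_a).}
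\]
\end{Theorem}

The result is proved in~\cite{CT} for all $\CC$-algebras and all Schatten ideals, and it extends to varieties by Zariski descent. The square itself is defined for all $\TT$ and is natural in $\TT$. By nilinvariance, $KH(Y;J_a)$ does not depend on $a$. The vertical fibres are $HC(Y;J_a)[1]$, and a ring has no cyclic homology in negative degrees. Hence
\begin{equation}\label{k0kh}
K_0(A\otimes J_1)=K_0(U;J_1)\cong KH_0(U;J_1).
\end{equation}

The operator trace defines a map of cyclic objects $\tr:HH(\TT;J_a)\to HH^\CC(\TT)$, natural in $\TT$, by
\[
(f_0\otimes b_0,\dots,f_q\otimes b_q)\longmapsto\tr(b_0\cdots b_q)\,(f_0,\dots,f_q).
\]
This makes sense on the relative complex, where one of the $b_i$ is of trace class. Let
\[
c:KH(\TT;J_1)\to HP^\CC(\TT)
\]
be the Chern character followed by $\tr$.

\begin{Lemma}\label{chern}
For $x\in K_0(A\otimes J_1)$, the class $c(x)\in HP_0^\CC(U)=\bigoplus_pH^{2p}(U,\CC)$ equals $\ch(\cl(x))$, up to a universal nonzero factor in each degree.
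\end{Lemma}

\begin{proof}
Write $x=[e]-[e_0]$. The Hochschild--Kostant--Rosenberg map sends $c(x)$ to constant multiples of the forms $\tr(e-e_0)$ and $\tr(e(de)^{2p})$, $p\geq1$. Their de Rham classes are invariant under smooth homotopies of idempotents in $e_0+\LL^1$. Over the core, $e$ is homotopic in this sense to $\pi(e_N)+(1-\Pi_N)e_0$ for large $N$. For this idempotent the claim is the usual Chern--Weil formula.
\end{proof}

\subsection{Hochschild homology of the Schatten tower}

Write $H_q(R,M)$ for the Hochschild homology over $\QQ$ of a ring $R$ with coefficients in a bimodule $M$. Since the ground field is $\QQ$, the next proof must in particular kill the differentials of transcendental constants. This is done with binary expansions.

\begin{Lemma}\label{key}
The pro-group $\{H_q(B,J_a)\}_a$ is zero for $q>0$. For $q=0$ it is isomorphic to $\CC$ by the trace.
\end{Lemma}

\begin{proof}
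For $k\geq0$ consider the rings of bounded families $B_k=\ell^\infty(\ZZ^k,B)$ and $Z_k=\ell^\infty(\ZZ^k,\CC)$. For real $a>0$ they have ideals
\begin{align*}
I_{k,a}&=\{x\in B_k: s_l(x_m)=O((l+|m|)^{-a})\},\\
\Lambda_{k,a}&=\{x\in Z_k: x_m=O((1+|m|)^{-a})\}.
\end{align*}
Let $I^f_{k,a}\subset I_{k,a}$ consist of the families of bounded rank. The towers $\{I_{0,a}\}$ and $\{J_a\}$ are interleaved, so we may prove the lemma for the first.

Let $(R,M)$ be $(Z_k,\Lambda_{k,a})$, or let $R=B_k$ and let $M$ be $I_{k,a}$, $I^f_{k,a}$ or their quotient. Write $C(R,M)$ for the homotopy coinvariants of $\ZZ^k$ on the Hochschild complex. It is computed by the Koszul complex of the operators $1-t_1,\dots,1-t_k$, where the $t_i$ are the shifts.

There are transition maps which lower $a$, and transition maps $\iota$ which raise $k$ by one. The latter extend elements of $R$ constantly in the new variable $j\in\ZZ$, and extend elements of $M$ by zero for $j\neq0$. Call a system of groups $W_{k,a}$ \emph{negligible} if for each $k$ there is a $k'\geq k$ such that, for each $a'$, the map $W_{k,a}\to W_{k',a'}$ is zero for large $a$. Negligible systems are closed under subquotients and extensions.

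We shall use the following observation twice. Write $t=t_{k+1}$, so that $(tx)_j=x_{j-1}$. Suppose a map from a $\ZZ^k$-module to a $\ZZ^{k+1}$-module has the form $(1-t)h$, with $h$ equivariant for $\ZZ^k$. Then it induces zero from $H_\bullet(\ZZ^k,-)$ to $H_\bullet(\ZZ^{k+1},-)$.

\smallskip
\emph{Step 1: the homology of $C(B_k,I_{k,a}/I^f_{k,a})$ is negligible in each degree.}
Take finitely many elements $x\in I_{k,a}$. List the right singular vectors of all their components in order of increasing $l+|m|$, where $l$ is the index of the singular value of $x_m$. Let $P_j$ project onto the span of the first $j$ vectors. Then $P_0=0$, each $P_j-P_{j-1}$ has rank at most one, and
\[
\sup_m\|x_m(1-P_j)\|=O\bigl((1+j)^{-a/(k+1)}\bigr).
\]
On the $\QQ[\ZZ^k]$-module generated by the chosen elements, define
\[
h(x)_{m,j}=x_m(1-P_j)\quad(j\geq0),\qquad h(x)_{m,j}=0\quad(j<0).
\]
This is an equivariant map into $I_{k+1,a/(k+1)}$, and it preserves bounded rank. All components of $(1-t)h(x)-\iota(x)$ have rank at most one. Thus $\iota=(1-t)h$ modulo $I^f$.

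Since $t$ fixes $\iota(B_k)$, the same identity holds on Hochschild $q$-chains, with $h\otimes\iota^{\otimes q}$ in place of $h$. A Koszul cycle involves only finitely many elements. By the observation, the $\ZZ^k$-homology of each term of the Hochschild complex is negligible. The spectral sequence of the double complex gives the claim.

\smallskip
\emph{Step 2: $C(Z_k,\Lambda_{k,a})\simeq C(B_k,I^f_{k,a})$.}
Fix a rank one projection $p\in B$. The map is induced by $z\mapsto z\cdot1$ on rings and $x\mapsto xp$ on bimodules, and it commutes with shifts and transitions. The $Z_k$-modules $B_kp$ and $pB_k$ are filtered unions of free modules, spanned by finite families which are orthonormal at each $m$. So they are flat. Writing a family of bounded rank as a matrix in such frames shows that
\[
I^f_{k,a}=B_kp\otimes_{Z_k}\Lambda_{k,a}\otimes_{Z_k}pB_k.
\]
As $pB_k\otimes_{B_k}B_kp=Z_k$, the claim is the cyclic invariance of Hochschild homology.

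\smallskip
\emph{Step 3: the homology of the cone of the summation map $C(Z_k,\Lambda_{k,a})\to\CC$ is negligible in each degree.}
Here $a$ is large enough for the sums to converge. Let $\mathcal P_k\subset Z_k$ consist of the families taking finitely many values, all in $\QQ(i)$. It is a filtered union of separable $\QQ$-algebras. We may therefore replace the Hochschild complex by the normalized complex relative to $\mathcal P_k$~\cite[1.2.13]{L}. Its terms are $\Lambda_{k,a}\otimes\bar Z_k^{\otimes q}$, where $\bar Z_k=Z_k/\mathcal P_k$ and the tensor products are over $\mathcal P_k$.

For $z\in\CC$, let $\{z\}$ be its representative modulo $\ZZ[i]$ in $[0,1)+i[0,1)$. Define
\[
w(x)_{m,j}=2^{-j}x_m,\qquad\phi(z)_{m,j}=\{2^jz_m\}\qquad(j\geq0),
\]
and let both vanish for $j<0$. Bounded families of Gaussian integers lie in $\mathcal P_{k+1}$. Hence, modulo $\mathcal P_{k+1}$, the map $\phi$ is additive, commutes with $i$ and with idempotents, and kills $\mathcal P_k$. It is thus a $\mathcal P_k$-linear map $\bar Z_k\to\bar Z_{k+1}$. If $\epsilon\in\mathcal P_{k+1}$ is the indicator function of $j\geq1$, then
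\[
tw(x)=2\epsilon\,w(x),\qquad 2t\phi(z)\equiv\epsilon\,\phi(z)\pmod{\mathcal P_{k+1}}.
\]
For $q\geq1$ put
\[
h(x\otimes z_1\otimes\dots\otimes z_q)=w(x)\otimes\phi(z_1)\otimes\iota z_2\otimes\dots\otimes\iota z_q.
\]
Then $th=\epsilon h$. Since $\{z_1\}\equiv z_1$ modulo $\mathcal P_k$, we get $(1-t)h=(1-\epsilon)h=\iota$. So the terms with $q\geq1$ have negligible $\ZZ^k$-homology.

The term $q=0$ gives the Koszul complex of $\Lambda_{k,a}$. In one variable, $1-t$ is injective, and a sequence with sum zero is $1-t$ applied to its partial sums. These lose only one power of decay. Taking the variables in turn, we find that $\{H_\bullet(\ZZ^k,\Lambda_{k,a})\}_a$ is pro-isomorphic to $\CC$ in degree zero.

\smallskip
\emph{Step 4: conclusion.}
Fix $q$. Let $W_a$ be $H_q(B,I_{0,a})$ if $q>0$, and the kernel of the trace on this group if $q=0$. By Steps 1--3 there is a $k$ such that, for each $a'$, the group $W_a$ maps to zero in the homology of $C(B_k,I_{k,a'})$ for large $a$.

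Let $B'$ be the algebra of bounded operators on $H\otimes\ell^2(\ZZ^k)$, and let $I'$ be its ideal of operators with $s_l=O(l^{-a'/(k+1)})$. Block diagonal operators and shifts give a homomorphism $B_k\rtimes\ZZ^k\to B'$, which sends $I_{k,a'}\rtimes\ZZ^k$ into $I'$. The map from the Hochschild homology of a ring to that of its crossed product factors through the homotopy coinvariants, which form the summand of the identity conjugacy class. Hence $W_a$ dies in $H_q(B',I')$ under
\[
b\mapsto b\otimes1,\qquad x\mapsto x\otimes p_0,
\]
where $p_0$ projects onto the basis vector at $0\in\ZZ^k$.

The same map on homology results if we use $b\mapsto b\otimes p_0$ on the ring. Indeed, both ring maps factor through $B\times B$ by sections of the first projection, and this projection induces an isomorphism $H_q(B\times B,I_{0,a})\cong H_q(B,I_{0,a})$. Finally, the corner embedding $b\mapsto b\otimes p_0$ gives $H_q(B,I_{0,a'/(k+1)})\cong H_q(B',I')$ by Morita invariance. So $W_a\to W_{a'/(k+1)}$ is zero. As $a'$ is arbitrary, the lemma follows.
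\end{proof}

\begin{Proposition}\label{limit}
For every smooth quasi-projective $Y$, the square
\[
\xymatrix{\mathrm{holim}_a\,K(Y;J_a)\ar[r]\ar[d]&HN^\CC(Y)\ar[d]\\ KH(Y;J_1)\ar[r]^-c&HP^\CC(Y)}
\]
is homotopy cartesian.
\end{Proposition}

\begin{proof}
By Theorem~\ref{ct}, the map on vertical fibres is the shift of
\[
\tr:\mathrm{holim}_a\,HC(Y;J_a)\to HC^\CC(Y).
\]
The complexes $HH(Y;J_a)$ are uniformly bounded below. By Connes' sequence and the Milnor sequence, it suffices to show that $\{HH_q(Y;J_a)\}_a\to HH^\CC_q(Y)$ is a pro-isomorphism for each $q$. By Mayer--Vietoris we may assume $Y=\mathrm{Spec}\,S$.

Put $R=S\otimes B$ and $I=S\otimes J_a$. Every finitely generated right ideal of $B$ has the form $xB$, and is isomorphic to $pB$, where $p$ projects onto $(\ker x)^\perp$. Thus $J_a$ is flat over $B$, and $I$ is flat over $R$. The homology of $R/I\otimes^L_RR/I$ is therefore $R/I$ in degree zero and $I/I^2$ in degree one. The system $I/I^2$ is pro-zero, because $J_a^2=J_{2a}$. Hence
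\[
H_q(R,R/I)=H_q(R/I,\,R/I\otimes^L_RR/I)\longrightarrow HH_q(R/I)
\]
is a pro-isomorphism, and so is $H_q(R,I)\to HH_q(Y;J_a)$.

The Hochschild complex of $(R,I)$ is the degreewise tensor product of the complexes of $(S,S)$ and $(B,J_a)$ over that of $(\CC,\CC)$. The first factor is degreewise free over the last. This gives a first quadrant spectral sequence
\[
\mathrm{Tor}^{HH_\bullet(\CC)}\bigl(HH_\bullet(S),H_\bullet(B,J_a)\bigr)\Rightarrow H_\bullet(R,I).
\]
The trace maps it to the analogous sequence
\[
\mathrm{Tor}^{HH_\bullet(\CC)}\bigl(HH_\bullet(S),\CC\bigr)\Rightarrow HH^\CC_\bullet(S).
\]
By Lemma~\ref{key}, this is a pro-isomorphism in each bidegree.
\end{proof}

\subsection{Logarithmic classes}

For a set $I$ of components of $D$, let $D_I$ be their intersection, with $D_\emptyset=X$. These varieties are smooth and projective. The categories $\Perf(D_I)$ form a cube under direct image.

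\begin{Definition}
For a localizing invariant $E$ of $\CC$-linear dg categories, $E^{\log}$ is the total cofibre of the cube $I\mapsto E(D_I)$.
\end{Definition}

Restriction to $U$ kills every vertex with $I\neq\emptyset$, so it induces a natural map $E^{\log}\to E(U)$. If $E$ is $\mathbb A^1$-invariant, then $E(Z)\to E(Y)\to E(Y\setminus Z)$ is a cofibre sequence for every smooth closed subvariety $Z$ of a smooth $Y$, by Tabuada and Van den Bergh~\cite{TV}. Induction on the number of components then shows that $E^{\log}\to E(U)$ is an equivalence. This applies to $KH(-;J_1)$ and to $HP^\CC$. For $HN^\CC$, the logarithmic theory sees the Hodge filtration.

\begin{Lemma}\label{loghodge}
The image of $HN_0^{\CC,\log}\to HP_0^\CC(U)$ is $\bigoplus_pF^pH^{2p}(U,\CC)$.
\end{Lemma}

\begin{proof}
Each $\Perf(D_I)$ is self-dual under the pairing $R\Gamma(D_I,-\otimes-)$, and direct image is dual to inverse image. The functor $HH^\CC$ to mixed complexes is symmetric monoidal. Therefore $HH^{\CC,\log}$ is the dual of the total fibre $M$ of the cube $HH^\CC(D_I)$ formed with inverse images.

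We apply the Hochschild--Kostant--Rosenberg theorem~\cite{We} together with the resolutions
\[
0\to\Omega^i_X(\log D)(-D)\to\Omega_X^i\to\bigoplus_{|I|=1}\Omega^i_{D_I}\to\bigoplus_{|I|=2}\Omega^i_{D_I}\to\cdots.
\]
By the degeneration recalled in Section~\ref{mht}, $M$ is equivalent to a finite-dimensional mixed complex with both differentials zero, and
\[
HP_0(M)=\bigoplus_qH_c^{2q}(U,\CC),\qquad HN_2(M)=\bigoplus_qF^{q+1}H_c^{2q}(U,\CC).
\]
For such a complex, the image of $HN_0(M^\vee)$ in $HP_0(M)^*$ is the annihilator of $HN_2(M)$. By~\eqref{duality}, Poincar\'e duality identifies this annihilator with $\bigoplus_pF^pH^{2p}(U,\CC)$.

It remains to compare Poincar\'e duality with the map $HP_0(M^\vee)\to HP_0^\CC(U)$. Restriction to $U$ is the integral transform with kernel $\OO_\Gamma$. So this map is the slant product with $\ch(\OO_\Gamma)\in H^\bullet(U\times X,U\times D)$. That class comes from cohomology with support in $\Gamma$, where it equals $[\Gamma]\cup\mathrm{Td}(U)^{-1}$ by Riemann--Roch. Up to the normalizing factors in each degree, our map is thus Poincar\'e duality followed by multiplication by $\mathrm{Td}(U)^{-1}$. The latter is a unit of the ring $\bigoplus_pF^pH^{2p}(U,\CC)$.
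\end{proof}

\begin{Theorem}\label{lift}
Let $x\in K_0(A\otimes J_1)$, and suppose that $\cl(x)$ is a Hodge class. Then there are classes $x_a\in K_0(-;J_a)^{\log}$, $a\geq1$, such that $x_{a+1}$ maps to $x_a$ and $x_1$ restricts to $x$.
\end{Theorem}

\begin{proof}
The square of Proposition~\ref{limit} is natural for dg functors. Total cofibres commute with homotopy limits of spectra, so we obtain a homotopy cartesian square
\[
\xymatrix{\mathrm{holim}_a\,K(-;J_a)^{\log}\ar[r]\ar[d]&HN^{\CC,\log}\ar[d]\\ KH(U;J_1)\ar[r]^-c&HP^\CC(U).}
\]
By Lemmas~\ref{chern} and~\ref{loghodge}, $c(x)$ lifts to the upper right corner. Hence the image of $x$ in $KH_0(U;J_1)$ lifts to the upper left corner, which gives the $x_a$. The restriction of $x_1$ equals $x$ by~\eqref{k0kh}.
\end{proof}

\section{Prequantization}\label{sec4}

Any class in $K_0(A\otimes J_1)$ lifts to each $K_0(A\otimes J_a)$, but the degrees of the lifts may grow with $a$. We now show that logarithmic lifts have bounded degree, and that such lifts can be made to converge.

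\subsection{Bounding the degree}

Infinite direct sums of operators give an Eilenberg swindle on $\TT\otimes B$, so $K(\TT\otimes B)=0$. The boundary map is therefore an isomorphism $\partial:K_1(\TT\otimes Q_a)\to K_0(\TT;J_a)$. Put $Q=\prod_aQ_a$, and let $\sigma:Q\to Q$ send $(q_a)$ to $(q_{a+1}\bmod J_a)$. An element of $A\otimes Q$ is precisely a sequence of elements of the $A\otimes Q_a$ whose degrees are uniformly bounded.

\begin{Proposition}\label{bounded}
For $x$ as in Theorem~\ref{lift}, there is a class $y\in K_1(A\otimes Q)$ with $\sigma y=y$, whose component in $K_1(A\otimes Q_1)$ has boundary $x$.
\end{Proposition}

\begin{proof}
Let $\mathcal C=\prod_a\Perf(Q_a)$, which also has a shift $\sigma$. For a smooth projective $Y$, the category $\Perf(Y)$ is dualizable among idempotent complete $\CC$-linear stable categories. Tensoring with it therefore preserves products. By Kasprowski and Winges~\cite[Theorem 1.3]{KW}, $K$-theory preserves products of small stable $\infty$-categories. Applying both facts to the $D_I$ gives
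\[
K(-\otimes\mathcal C)^{\log}\simeq\prod_aK(-\otimes Q_a)^{\log}.
\]
So the sequence $(\partial^{-1}x_a)$ is a $\sigma$-invariant class on the left. It restricts to a $\sigma$-invariant class in $K_1(A\otimes\mathcal C)$. It suffices to construct a homomorphism
\[
K_1(A\otimes\mathcal C)\to K_1(A\otimes Q)
\]
which commutes with $\sigma$ and with the projections to $K_1(A\otimes Q_a)$.

Let $\mathcal D$ be the following dg category. An object is a family $(P_{a,i})_{a\geq1,\,i\in\ZZ}$ of finitely generated projective $Q_a$-modules, almost all zero for each fixed $a$, with a differential in $A\otimes\prod_{a,i}\Hom(P_{a,i},P_{a,i-1})$. The morphisms of degree $r$ are $A\otimes\prod_{a,i}\Hom(P_{a,i},P'_{a,i+r})$. This category contains $A\otimes\mathcal C$ and is closed under shifts and cones.

Its closed morphisms of degree zero form an exact category $\mathcal E$, whose exact sequences are those which split when differentials are ignored. Let $\mathcal E_0$ be the subcategory of contractible objects. By Waldhausen's fibration theorem~\cite{Wa}, the connective $K$-theory of $\mathcal D$ is the cofibre of $K(\mathcal E_0)\to K(\mathcal E)$.

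Since $Q_a\cong Q_a^2$ as modules, every finitely generated projective $Q_a$-module is a summand of $Q_a$. Hence
\[
P^+=A\otimes\prod_a\bigoplus_{i\text{ even}}P_{a,i},\qquad P^-=A\otimes\prod_a\bigoplus_{i\text{ odd}}P_{a,i}
\]
are finitely generated projective $A\otimes Q$-modules, and they are exact functors on $\mathcal E$. On $\mathcal E_0$, the cycles $Z^\pm\subset P^\pm$ are also projective and exact in $P$, and there are natural exact sequences $0\to Z^\pm\to P^\pm\to Z^\mp\to0$. The additivity theorem gives a natural null-homotopy of $K(P^+)-K(P^-)$ on $K(\mathcal E_0)$. We obtain a map $K_1(\mathcal D)\to K_1(A\otimes Q)$.

This construction commutes with $\sigma$ and with projection to one factor. For one factor, it is left inverse to the equivalence between the $K$-theory of projective modules and that of bounded complexes. So it has the required properties.
\end{proof}

\subsection{Passing to the limit}

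For $f,g\in M_r(A\otimes B)$ put $\varrho=1-gf$ and
\[
e(f,g)=\begin{pmatrix}f(1+\varrho)\\ \varrho\end{pmatrix}\begin{pmatrix}g&\varrho\end{pmatrix}
=\begin{pmatrix}1-(1-fg)^2&f(1+\varrho)\varrho\\ \varrho g&\varrho^2\end{pmatrix}.
\]
This is an idempotent, because $gf(1+\varrho)+\varrho^2=1$. Identify $\mathrm{diag}(1,0)$ with $e_0$. If $f$ and $g$ are mutually inverse modulo $J_a$, then $e(f,g)-e_0$ has coefficients in $J_a$, and $[e(f,g)]-[e_0]$ is the usual formula for $\partial[f]$. For invertible $u$ we have
\begin{equation}\label{conj}
e(fu,u^{-1}g)-e_0=\mathrm{diag}(1,u^{-1})\,\bigl(e(f,g)-e_0\bigr)\,\mathrm{diag}(1,u).
\end{equation}

\begin{Proposition}\label{telescope}
Let $y\in K_1(A\otimes Q)$ satisfy $\sigma y=y$, and let $x\in K_0(A\otimes J_1)$ be the boundary of its first component. Then $\cl(x)$ is the class of a smoothing bundle.
\end{Proposition}

\begin{proof}
Represent $y$ by $f\in GL_r(A\otimes Q)$. After increasing $r$, we have $\sigma f=fu$, where $u$ is a product of $s$ elementary matrices. Choose $d$ such that $f$, $f^{-1}$ and these elementary matrices have entries in $V_d\otimes Q$. Lifting their components to $V_d\otimes B$ gives matrices $f_a,g_a$ and products $u_a$ of $s$ elementary matrices. Modulo $J_a$, the matrices $f_a$ and $g_a$ are mutually inverse, and
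\[
v_a=f_{a+1}-f_au_a,\qquad w_a=g_{a+1}-u_a^{-1}g_a
\]
vanish. Put $V=V_{(s+1)d}$.

The ideal $J_a$ is complete for the metric given by $|k|_a=\sum_ls_l(k)^{1/a}$. If $|k|_a\leq1$, then $|k|_b\leq|k|_a$ for $b\leq a$. Fix $0<\varepsilon<1$. We shall construct $f'_a,g'_a\in M_r(V\otimes B)$, starting with $f'_1=f_1$ and $g'_1=g_1$, such that:
\begin{enumerate}
\item the coefficients of $f'_a-f_a$ and $g'_a-g_a$ have finite rank;
\item each coefficient $k$ of $e(f'_{a+1},g'_{a+1})-e(f'_a,g'_a)$ satisfies $|k|_a\leq\varepsilon2^{-a}$.
\end{enumerate}
All these idempotents lie in $V'\otimes M_{2r}(B)$ for a single finite-dimensional space $V'\subset A$, whose basis we fix.

Suppose $f'_a,g'_a$ are given. Let $P\in B$ be a finite rank projection whose range contains the ranges of the coefficients in (1) and of their adjoints. Form $\tilde u$ from $u_a$ by replacing the off-diagonal entry $b$ of each elementary factor with $(1-P)b(1-P)$. Then $\tilde u$ is invertible, and it agrees with $u_a$ modulo finite rank. Moreover
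\[
\tilde u^{\pm1}-1=(1-P)(\tilde u^{\pm1}-1)(1-P),
\]
with coefficients bounded independently of $P$. In particular
\[
f'_a\tilde u=(f'_a-f_a)+f_a\tilde u,\qquad \tilde u^{-1}g'_a=(g'_a-g_a)+\tilde u^{-1}g_a,
\]
so both matrices still have entries in $V\otimes B$.

For $k\in J_a$, both $(1-P)k$ and $k(1-P)$ tend to zero in $J_a$ as $P$ increases to $1$. By~\eqref{conj}, we may choose $P$ so that $e(f'_a\tilde u,\tilde u^{-1}g'_a)$ is as close as we like to $e(f'_a,g'_a)$ in $J_a$. Having fixed $P$, take a second finite rank projection $P'$ and put
\begin{align*}
f'_{a+1}&=f'_a\tilde u+(1-P')v_a(1-P'),\\
g'_{a+1}&=\tilde u^{-1}g'_a+(1-P')w_a(1-P').
\end{align*}
These have entries in $V\otimes B$ and satisfy (1). The added terms tend to zero in $J_a$ as $P'$ increases to $1$. Since $e(f,g)$ is a noncommutative polynomial in $f$ and $g$, condition (2) holds for large $P'$.

By (1) and (2), for each $b$ the sequence $e(f'_a,g'_a)-e_0$, $a\geq b$, is Cauchy in $V'\otimes M_{2r}(J_b)$. The limit of the $e(f'_a,g'_a)$ is therefore an idempotent $e$ such that $e-e_0$ has coefficients in every $J_b$. For small $\varepsilon$ it is close to $e(f_1,g_1)$ on the core, so $\cl(e)=\cl(x)$. By Lemma~\ref{truncation}, $e$ is a smoothing bundle in a suitable basis.
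\end{proof}

\subsection{Prequantization of Hodge classes}

\begin{Theorem}\label{main}
Let $U$ be a smooth affine complex variety of dimension $n$, and let $\xi\in K^0(U)$. The following are equivalent.
\begin{enumerate}
\item $\ch_p(\xi)\in F^pH^{2p}(U,\CC)$ for all $p$.
\item $\xi$ is the class of a smoothing bundle.
\item There is a $d$ such that $\xi$ is represented by an approximate projector of degree $d$ and of every accuracy.
\item $\xi$ is represented by an approximate projector of some degree $d$ and accuracy $a>2nd$.
\end{enumerate}
In particular, the image of $K_0(\OO(U)\otimes\mathcal S)$ in $K^0(U)$ is exactly the group of Hodge classes.
\end{Theorem}

\begin{proof}
Assume (1). By Proposition~\ref{traceclass}, $\xi=\cl(x)$ for some $x\in K_0(A\otimes J_1)$. Theorem~\ref{lift} and Propositions~\ref{bounded} and~\ref{telescope} then give (2). Since $\mathcal S$ lies in every Schatten ideal, (2) implies (3) by Lemma~\ref{truncation}. Clearly (3) implies (4), and (4) implies (1) by Proposition~\ref{necessity}.
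\end{proof}

\begin{Corollary}\label{dichotomy}
For an integer $a\geq1$, let $d_\xi(a)$ be the least degree of an approximate projector of accuracy $a$ representing $\xi$. If $\xi$ is a Hodge class, then $d_\xi$ is bounded. Otherwise there is a constant $C$ with
\[
\frac{a}{2n}\leq d_\xi(a)\leq Ca\quad\text{for all }a.
\]
\end{Corollary}

\begin{proof}
Only the upper bound remains to be proved. By Proposition~\ref{traceclass} and Lemma~\ref{truncation}, $\xi$ is represented by an approximate projector $(e_N)$ of accuracy $1$ and some degree $d$. Let $h$ be the polynomial of degree at most $2a-1$ which is $0$ modulo $t^a$ and $1$ modulo $(t-1)^a$. Then $(t^2-t)^a$ divides $h^2-h$, and $t^2-t$ divides $h-t$. So $(h(e_N))$ has accuracy $a$ and degree $(2a-1)d$, and it still represents $\xi$.
\end{proof}

\section{Applications and examples}\label{sec5}

\subsection{The full Hodge filtration}

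Taking products with curves, we can describe the rational classes in every $F^pH^k$. Fix $p,k\geq0$, and define an affine variety $W$, a class $\gamma\in H^\bullet(W,\QQ)$ and an integer $q$ as follows.
\begin{itemize}
\item If $k\geq2p$, let $W=(\CC^*)^{k-2p}$, let $\gamma$ generate $H^{k-2p}(W,\QQ)$, and put $q=k-p$.
\item If $k<2p$, let $W$ be the product of $2p-k$ once-punctured elliptic curves. Let $\gamma$ be a product of nonzero rational classes of degree one, one from each factor, and put $q=p$.
\end{itemize}

\begin{Corollary}
A class $\alpha\in H^k(U,\QQ)$ lies in $F^p$ if and only if a nonzero multiple of $\alpha\times\gamma\in H^{2q}(U\times W,\QQ)$ is the Chern character of a smoothing bundle on $U\times W$.
\end{Corollary}

\begin{proof}
In both cases $\gamma$ lies in $F^{q-p}$ but not in $F^{q-p+1}$. By the K\"unneth formula, $\alpha\in F^p$ if and only if $\alpha\times\gamma\in F^q$. Some nonzero multiple of $\alpha\times\gamma$ is the Chern character of a topological class, and Theorem~\ref{main} applies to that class.
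\end{proof}

\subsection{Projective varieties}

\begin{Corollary}\label{projective}
Let $Z$ be a smooth projective variety and $Y\to Z$ a Jouanolou device. A class $\xi\in K^0(Z)$ has $\ch_p(\xi)\in H^{p,p}(Z)$ for all $p$ if and only if its pullback to $Y$ is the class of a smoothing bundle. The Hodge conjecture holds for $Z$ if and only if, for every smoothing bundle $e$ on $Y$, some positive multiple of $\cl(e)$ is the class of a smoothing bundle $e'$ for which $e'-e_0$ has finitely many nonzero entries.
\end{Corollary}

\begin{proof}
Pullback to $Y$ is an isomorphism on algebraic $K_0$, on topological $K$-theory, and on cohomology with its Hodge filtration. A rational class in $F^pH^{2p}(Z,\CC)$ has type $(p,p)$. The first assertion thus follows from Theorem~\ref{main}. The second follows from the first, because the Chern characters of algebraic bundles on $Z$ span the rational classes of algebraic cycles.
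\end{proof}

\subsection{Examples}

\begin{Example}
Let $U$ be the complement of a smooth cubic in $\PP^2$. Here $H^2(U,\ZZ)=\ZZ_3\oplus\ZZ^2$ and $F^1H^2=H^2$, while only the torsion classes come from algebraic line bundles~\cite{GL}. By Theorem~\ref{main}, the non-algebraic meromorphic line bundles constructed in~\cite{GL} have the classes of smoothing bundles. No nonzero multiple of these classes is represented by a finite idempotent matrix of regular functions.
\end{Example}

\begin{Example}
On $\CC^*\times\CC^*$, the Deligne line bundle has first Chern class $(2\pi i)^{-2}\,d\log x\wedge d\log y$. This class has weight four, so it is not the class of a meromorphic line bundle~\cite{GL}. It lies in $F^1$, so the Deligne line bundle does have the class of a smoothing bundle. The entries of that idempotent are Laurent polynomials of bounded degree.
\end{Example}

\begin{Example}
On a very general hypersurface $Z\subset\PP^4$ of degree $125$, the degree of every curve is divisible by $5$, by a theorem of Koll\'ar~\cite{Ko}. Since $H^\bullet(Z,\ZZ)$ is torsion free, the generator of $H^4(Z,\ZZ)$ is $\ch_2(\xi)=-c_2(\xi)$ for some $\xi\in K^0(Z)$ of rank zero with $c_1(\xi)=0$. All even cohomology of $Z$ has type $(p,p)$. So $\xi$ is the class of a smoothing bundle on a Jouanolou device, although it is not algebraic. The integral form of Theorem~\ref{main} therefore fails for finite matrices even in pure weight.
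\end{Example}

\begin{Remark}
Corollary~\ref{projective} reformulates the Hodge conjecture and does not decide it. Our proof gives no effective value for the degree $d$ in Theorem~\ref{main}. We have also not determined the kernel of $\cl$ on $K_0(A\otimes\mathcal S)$, which would play the role of the meromorphic Jacobian of~\cite{GL}.
\end{Remark}

\end{document}
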